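\documentclass[letterpaper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\KK{\mathbb K}
\let\kk\Bbbk
\def\mm{\mathfrak m}
\let\epsilon\varepsilon
\let\setminus\smallsetminus

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\wdt}{width}

\begin{document}

\title{Cohomological width and syzygies}
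\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that any continuous map from a product of \(n\)~spheres to a space of dimension~\(q\)
  has a fibre on which \(n-q\) of the spherical generators remain linearly independent.
  This is sharp, and it holds for spheres of all dimensions and over any field.
  It settles a problem left open by Alagalingam, who treated circles
  and odd spheres of a common dimension at least~\(n+2\).
  We obtain the analogous sharp result for products of projective spaces.

  For an arbitrary finite complex we bound Gromov's cohomological width in even degrees
  by the syzygies of the rational cohomology ring.
  The bound applies to flag manifolds and to manifolds whose cohomology is a Koszul algebra,
  and it is attained by all quasitoric manifolds over products of simplices.
\end{abstract}

\maketitle

\section{Introduction}

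Let \(X\) be a compact space and \(Y\) a space of dimension~\(q\).
The \emph{cohomological width} of~\(X\) over~\(Y\) in degree~\(k\) is
\begin{equation}
  \wdt_{k}(X/Y) = \min_{f}\,\max_{y\in Y}\,\rk\bigl(H^{k}(X)\to H^{k}(f^{-1}(y))\bigr),
\end{equation}
where \(f\) runs through all continuous maps~\(X\to Y\).
A lower bound for it is a kind of waist inequality:
However one sweeps out~\(X\) with \(q\)~parameters, some fibre retains a definite part of the cohomology of~\(X\).

The first inequalities of this type are due to Gromov~\cite{Gromov:1},~\cite{Gromov:2}.
He used isoperimetric inequalities in algebras for real-valued maps
and a Lusternik--Schnirelmann argument for general targets.
For the torus~\(T^{n}\) in degree~\(1\), these methods give the bounds~\(n-2\) and~\(\lfloor n/(q+1)\rfloor\), respectively,
and they extend to products of higher-dimensional spheres, see~\cite[Sec.~1]{Alagalingam}.
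On the other hand, the height functions on \(q\)~of the factors show that the width of~\((S^{p})^{n}\) over~\(\R^{q}\) in degree~\(p\) is at most~\(n-q\).
Gromov asked whether minimal models could be used to prove such inequalities \cite[Secs.~4.1,~4.13\,D]{Gromov:2}.
By a filling argument in spaces of cycles, combined with rational homotopy theory,
Alagalingam closed the gap in the following cases \cite[Thms.~1.4,~1.5]{Alagalingam}.

\begin{theorem}[Alagalingam]
  \label{thm:alagalingam}
  Let \(Y\) be a manifold of dimension~\(q\le n\), and take rational coefficients.
  Then \(\wdt_{1}(T^{n}/Y)=n-q\).
  If \(Y\) is orientable, \(p\ge3\) is odd and \(n\le p-2\), then \(\wdt_{p}((S^{p})^{n}/Y)=n-q\).
\end{theorem}

Alagalingam suspected that the hypothesis~\(n\le p-2\) is unnecessary.
It excludes for example every product of two or more \(3\)-spheres.
We prove that it can indeed be dropped,
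along with the restrictions on the parity of~\(p\), on the target and on the coefficients.

\begin{theorem}
  \label{thm:main}
  Let \(Y\) be a manifold or a finite polyhedron of dimension~\(q\), and take coefficients in any field~\(\kk\).
  \begin{enumerate}
  \item \label{thm:main-1}
    For all~\(p\ge1\) and~\(n\ge q\) one has
    \begin{equation*}
      \wdt_{p}\bigl((S^{p})^{n}/Y\bigr)=n-q.
    \end{equation*}
  \item \label{thm:main-2}
    Let \(\KK\in\{\R,\C,\HH\}\) and \(p=\dim_{\R}\KK\). If \(\KK=\R\), assume that \(\kk\) has characteristic~\(2\).
    For~\(1\le m_{1}\le\dots\le m_{n}\) one has
    \begin{equation*}
      \wdt_{p}\bigl(\KK P^{m_{1}}\times\dots\times\KK P^{m_{n}}/Y\bigr)=n-s,
    \end{equation*}
    where \(s\le n\) is maximal such that \(m_{1}+\dots+m_{s}\le q\).
  \end{enumerate}
  The lower bounds hold for any metrizable space~\(Y\) of dimension at most~\(q\).
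\end{theorem}

The difficulty is that the classes vanishing on a fibre change from one fibre to the next.
A cup length argument needs classes that vanish on all fibres, and in degree~\(p\) there may be none.
Instead of filling cycles, we remove the factors one at a time and decide locally on~\(Y\) how to do so.
Where the current generator vanishes on the fibres, we use it to lower the dimension of the target.
Elsewhere we fix the corresponding coordinate.

Our second result requires no product structure.
It says that a map with small fibres forces the cohomology ring to have syzygies of low degree.

\begin{theorem}
  \label{thm:syzygy}
  Assume that \(\kk\) has characteristic~\(0\).
  Let \(X\) be a non-empty finite complex, let \(V\subset H^{p}(X)\) be a subspace where \(p\ge2\) is even, and set \(R=\Sym(V)\).
  Suppose that \(f\) is a map from~\(X\) to a space of dimension at most~\(q\)
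  such that the kernel of~\(V\to H^{p}(f^{-1}(y))\) has dimension at least~\(s\) for all~\(y\). Then
  \begin{equation*}
    \Tor^{R}_{s}\bigl(H^{*}(X),\kk\bigr)
  \end{equation*}
  is non-zero in some internal degree less than or equal to~\((s+q)p\).
\end{theorem}

Vanishing theorems for syzygies therefore translate into waist inequalities.

\begin{corollary}
  \label{thm:ci-koszul}
  Assume that \(\kk\) has characteristic~\(0\) and that \(\dim Y\le q\).
  Let \(X\) be a connected finite complex whose cohomology is generated by~\(H^{p}(X)\), where \(p\ge2\) is even.
  Set \(n=\dim H^{p}(X)\).
  \begin{enumerate}
  \item \label{thm:ci}
    If \(H^{*}(X)\) is a complete intersection with relations of degrees~\((m_{i}+1)p\), where \(1\le m_{1}\le\dots\le m_{n}\),
    then \(\wdt_{p}(X/Y)\ge n-s\) with \(s\) as in Theorem~\ref{thm:main}\,\eqref{thm:main-2}.
  \item \label{thm:koszul}
    If \(H^{*}(X)\) is a Koszul algebra and satisfies Poincaré duality with top degree~\(dp\),
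    then \(\wdt_{p}(X/Y)\ge d-q\).
  \end{enumerate}
\end{corollary}

Section~\ref{sec:first} contains the facts about coverings that we need, as well as the upper bounds.
We prove Theorem~\ref{thm:main} in Section~\ref{sec:products} and Theorem~\ref{thm:syzygy} in Section~\ref{sec:syzygies};
these two sections are independent of each other.
Corollary~\ref{thm:ci-koszul} and further sharp cases follow in Section~\ref{sec:applications}.
In Section~\ref{sec:comments} we point out the limits of our results.

Throughout, spaces are metrizable and maps continuous.
Dimension means covering dimension, with \(\dim\emptyset=-1\).
We use Čech cohomology with coefficients in a field~\(\kk\),
and we say that a class \emph{vanishes on} a subset if its restriction to it is zero.
We write \([n]=\{1,\dots,n\}\).

\section{First properties}
\label{sec:first}

The cohomology of a closed subset is the direct limit of the cohomology of its open neighbourhoods \cite[Sec.~6.6]{Spanier}.
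Hence classes on a closed subset, and identities between them, extend to some neighbourhood.
If \(\alpha\) and~\(\beta\) vanish on open sets~\(U\) and~\(U'\), respectively, then \(\alpha\beta\) vanishes on~\(U\cup U'\).
A class that vanishes on each of several disjoint open sets vanishes on their union.
We use these facts without further mention.

Let \(K\) be a finite simplicial complex and \(K'\) its barycentric subdivision.
We write \(\st(v)\) for the open star in~\(K\) of a vertex~\(v\),
and \(\st'(\sigma)\) for the open star in~\(K'\) of the barycentre of a simplex~\(\sigma\). Set
\begin{equation}
  \label{eq:def-O-B}
  O_{j}=\bigcup_{\dim\sigma=j}\st'(\sigma),
  \qquad
  B_{m}=K\setminus(O_{0}\cup\dots\cup O_{m-1}).
\end{equation}
The following two lemmas are standard.

\begin{lemma}
  \label{thm:stars}
  Let \(L\subset K\) be a subcomplex.
  \begin{enumerate}
  \item \label{thm:stars-1}
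    The union defining~\(O_{j}\) is disjoint.
  \item \label{thm:stars-2}
    The set~\(\st'(\sigma)\) lies in~\(\st(v)\) for each vertex~\(v\) of~\(\sigma\).
    It meets~\(L\) only if \(\sigma\) belongs to~\(L\).
  \item \label{thm:stars-3}
    The set~\(L\cap B_{m}\) is a subcomplex of~\(K'\).
    It is empty if \(\dim L<m\), and otherwise of dimension at most~\(\dim L-m\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  An open simplex of~\(K'\) corresponds to a chain~\(\sigma_{0}\subsetneq\dots\subsetneq\sigma_{l}\) of simplices of~\(K\).
  It lies in the interior of~\(\sigma_{l}\), and it is part of~\(\st'(\sigma)\) exactly if \(\sigma\) occurs in the chain.
  This gives the first two claims.
  The open simplex is part of~\(L\cap B_{m}\) exactly if \(\sigma_{l}\) belongs to~\(L\) and \(\dim\sigma_{0}\ge m\).
  In this case \(l\le\dim L-m\).
\end{proof}

\begin{lemma}
  \label{thm:nerve}
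  Let \(f\colon X\to Y\) be a map with \(X\) compact and \(\dim Y\le q\).
  For each~\(y\in Y\) let \(U_{y}\) be an open neighbourhood of~\(f^{-1}(y)\).
  Then there is a map~\(g\) from~\(X\) to a finite simplicial complex~\(K\) of dimension at most~\(q\)
  such that for each vertex~\(v\) the set~\(g^{-1}(\st(v))\) lies in some~\(U_{y}\).
\end{lemma}

\begin{proof}
  The sets~\(f(X)\setminus f(X\setminus U_{y})\) form an open cover of the compact space~\(f(X)\), whose dimension is at most~\(q\).
  Choose a finite open refinement of multiplicity at most~\(q+1\), and let \(K\) be its nerve.
  A subordinate partition of unity defines a map~\(f(X)\to K\), which we compose with~\(f\).
\end{proof}

We now dispose of the easy half of Theorem~\ref{thm:main}.
To treat both parts together, we set \(m_{1}=\dots=m_{n}=1\) in the case of spheres, so that \(s=q\).

\begin{lemma}
  \label{thm:upper}
  The widths in Theorem~\ref{thm:main} are at most~\(n-s\).
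\end{lemma}

\begin{proof}
  Each fibre of the map
  \begin{equation}
    \KK P^{m}\to\Delta^{m},
    \qquad
    [z_{0}:\dots:z_{m}]\mapsto\frac{1}{\|z\|^{2}}\bigl(|z_{0}|^{2},\dots,|z_{m}|^{2}\bigr)
  \end{equation}
  lies in an affine chart. Likewise, each fibre of a height function~\(S^{p}\to\Delta^{1}\) lies in a contractible subset.
  Apply these maps to the first \(s\)~factors and forget the others.
  The first \(s\)~generators of~\(H^{p}\) then vanish on all fibres.
  The target~\(\Delta^{m_{1}}\times\dots\times\Delta^{m_{s}}\) is a ball of dimension at most~\(q\), hence embeds into~\(Y\).
\end{proof}

\section{Products}
\label{sec:products}

The induction below passes from a product to rather arbitrary closed subsets of it.
We therefore work in the following setting.

For~\(i\in[n]\) let \(M_{i}\) be a closed connected manifold of dimension~\(m_{i}p_{i}\), where \(m_{i}\),~\(p_{i}\ge1\),
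and let \(u_{i}\in H^{p_{i}}(M_{i})\). Choose base points~\(*\in M_{i}\).
Note that \(u_{i}\) vanishes on~\(*\) and \(u_{i}^{m_{i}}\) on~\(M_{i}\setminus *\).
Let \(X\) be a compact space with maps~\(\phi_{i}\colon X\to M_{i}\), and set \(x_{i}=\phi_{i}^{*}(u_{i})\).
For a closed subset~\(F\subset X\) define
\begin{equation}
  D(F)=\bigl\{\,i\in[n] \bigm| \text{\(x_{i}|_{F}\) lies in the ideal \((x_{1}|_{F},\dots,x_{i-1}|_{F})\) of \(H^{*}(F)\)}\,\bigr\}.
\end{equation}
The classes~\(x_{i}|_{F}\) with~\(i\notin D(F)\) are linearly independent.
For~\(D\subset[n]\) we write
\begin{equation}
  m(D)=\sum_{i\in D}m_{i}.
\end{equation}

\begin{lemma}
  \label{thm:elimination}
  Let \(g\colon X\to K\) be a map to a finite polyhedron that is the union of finitely many closed subpolyhedra~\(K_{c}\).
  Assume that for each~\(c\) there is a subset~\(D_{c}\subset[n]\) such that
  \begin{equation}
    \label{eq:budget}
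    \dim K_{c}<m(D_{c})
    \qquad\text{and}\qquad
    D_{c}\subset D(g^{-1}(z))\quad\text{for all \(z\in K_{c}\).}
  \end{equation}
  Then \(x_{1}^{m_{1}}\cdots x_{n}^{m_{n}}=0\) in~\(H^{*}(X)\).
\end{lemma}

\begin{proof}
  We argue by induction on~\(n\).
  For~\(n=0\) all~\(K_{c}\) are empty. Hence so is \(X\), and \(H^{*}(X)=0\).

  Let \(n\ge1\) and write \(m=m_{1}\).
  Let \(K_{+}\) be the union of the~\(K_{c}\) with~\(1\in D_{c}\), and \(K_{-}\) the union of the remaining ones.
  The class~\(x_{1}\) vanishes on each fibre over~\(K_{+}\), hence over some neighbourhood of each point of~\(K_{+}\).
  We triangulate~\(K\) such that all~\(K_{c}\) are subcomplexes,
  and so finely that \(x_{1}\) vanishes on~\(g^{-1}(\st(v))\) for each vertex~\(v\) of~\(K_{+}\).
  With \(B=B_{m}\) as in~\eqref{eq:def-O-B}, consider the closed set
  \begin{equation}
    Z = g^{-1}\bigl(K_{+}\cap(B\cup K_{-})\bigr) \;\cup\; \bigl(g^{-1}(K_{-})\cap\phi_{1}^{-1}(*)\bigr).
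  \end{equation}

  We claim that \(x_{1}^{m}\) vanishes on~\(X\setminus Z\).
  Since \(K=K_{+}\cup K_{-}\), this complement is the disjoint union of the open sets
  \begin{equation}
    U_{+}=g^{-1}\bigl(K\setminus(B\cup K_{-})\bigr)
    \qquad\text{and}\qquad
    U_{-}=g^{-1}(K\setminus K_{+})\setminus\phi_{1}^{-1}(*).
  \end{equation}
  The set~\(U_{-}\) maps to~\(M_{1}\setminus *\), so \(x_{1}^{m}\) vanishes on it.
  The set~\(U_{+}\) is the union of the open sets~\(g^{-1}(O_{j}\setminus K_{-})\) for~\(0\le j<m\).
  By Lemma~\ref{thm:stars}, each of them is a disjoint union of open sets contained in
  sets of the form~\(g^{-1}(\st(v))\) with~\(v\in K_{+}\).
  Thus \(x_{1}\) vanishes on each of these \(m\)~sets, and \(x_{1}^{m}\) vanishes on~\(U_{+}\). This proves the claim.

  Next we apply the induction hypothesis to~\(Z\) and the maps~\(\phi_{2}\),~\dots,~\(\phi_{n}\). Set
  \begin{equation}
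    \tilde D_{c}=D_{c}\setminus\{1\},
    \qquad
    \tilde K_{c}=\begin{cases}
      K_{c}\cap B & \text{if \(1\in D_{c}\),} \\
      K_{c} & \text{otherwise.}
    \end{cases}
  \end{equation}
  The union of the polyhedra~\(\tilde K_{c}\) is \((K_{+}\cap B)\cup K_{-}\), which contains~\(g(Z)\).
  From Lemma~\ref{thm:stars}\,\eqref{thm:stars-3} we get \(\dim\tilde K_{c}<m(\tilde D_{c})\).
  Moreover, \(x_{1}\) vanishes on each fibre~\(Z\cap g^{-1}(z)\):
  For~\(z\in K_{+}\) it already vanishes on~\(g^{-1}(z)\), and for~\(z\notin K_{+}\) the fibre lies in~\(\phi_{1}^{-1}(*)\).
  For~\(z\in\tilde K_{c}\) and~\(i\in\tilde D_{c}\) it follows from~\eqref{eq:budget}
  that on~\(Z\cap g^{-1}(z)\) the class~\(x_{i}\) belongs to the ideal generated by~\(x_{2}\),~\dots,~\(x_{i-1}\).

  By induction, \(x_{2}^{m_{2}}\cdots x_{n}^{m_{n}}\) vanishes on~\(Z\), hence on an open neighbourhood of~\(Z\).
  This neighbourhood and~\(X\setminus Z\) cover~\(X\), so the product with~\(x_{1}^{m}\) is zero.
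\end{proof}

\begin{proposition}
  \label{thm:product}
  Assume that \(x_{1}^{m_{1}}\cdots x_{n}^{m_{n}}\ne0\).
  Then any map~\(f\colon X\to Y\) with \(\dim Y\le q\) has a fibre~\(F\) such that \(m(D(F))\le q\).
\end{proposition}

\begin{proof}
  Suppose that \(m(D(F))>q\) for all fibres~\(F\).
  For each~\(y\in Y\) choose an open neighbourhood~\(U_{y}\) of~\(f^{-1}(y)\)
  such that \(x_{i}\in(x_{1},\dots,x_{i-1})\) in~\(H^{*}(U_{y})\) for all~\(i\in D(f^{-1}(y))\).
  Let \(g\colon X\to K\) be as in Lemma~\ref{thm:nerve}.
  For a vertex~\(v\) of~\(K\), let \(K_{v}\) be its closed star in~\(K'\).
  These subpolyhedra cover~\(K\), and \(K_{v}\subset\st(v)\).
  Pick \(y\) with~\(g^{-1}(\st(v))\subset U_{y}\) and set \(D_{v}=D(f^{-1}(y))\).
  Then \eqref{eq:budget} holds because \(\dim K_{v}\le q\).
  Lemma~\ref{thm:elimination} now contradicts our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
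  Let the~\(\phi_{i}\) be the projections onto the factors and the~\(u_{i}\) the generators of degree~\(p\).
  For the fibre~\(F\) given by Proposition~\ref{thm:product}, the set~\(D(F)\) has at most \(s\)~elements
  since the~\(m_{i}\) are weakly increasing.
  So at least \(n-s\) of the~\(x_{i}\) are linearly independent on~\(F\).
  The reverse inequality is Lemma~\ref{thm:upper}.
\end{proof}

The same proof shows that for spheres of different dimensions some fibre keeps \(n-q\) of the generators independent.
Over the rationals one does not even need a product.

\begin{corollary}
  \label{thm:odd}
  Let \(X\) be a finite complex, and let \(x_{1}\),~\dots,~\(x_{n}\in H^{*}(X;\Q)\) be classes of odd degrees with non-zero product.
  Then any map from~\(X\) to a space of dimension at most~\(q\) has a fibre on which at least \(n-q\) of the~\(x_{i}\) are linearly independent.
\end{corollary}

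\begin{proof}
  By a theorem of Serre~\cite[Ch.~V]{Serre}, any rational class of odd degree~\(p\) on a finite complex
  is the pull-back of a rational class under some map to~\(S^{p}\).
  Hence Proposition~\ref{thm:product} applies with all~\(m_{i}=1\).
\end{proof}

This covers the primitive generators of a compact connected Lie group of rank~\(n\).
It also covers the manifolds with the rational homotopy type of~\((S^{p})^{n}\), \(p\)~odd,
which are considered in~\cite[Thm.~1.5]{Alagalingam} for~\(n\le p-2\).

\section{Syzygies}
\label{sec:syzygies}

In this section \(\kk\) has characteristic~\(0\), and \(p\ge2\) is even.
Theorem~\ref{thm:syzygy} is obvious for~\(s=0\), so we assume \(s\ge1\).

Let \(S=\kk[t_{1},\dots,t_{s}]\) with generators of degree~\(p\), and let \(\mm=(t_{1},\dots,t_{s})\).
We write \(\mathbf D(S)\) for the derived category of differential graded (dg) \(S\)-modules.
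A complex of graded \(S\)-modules is considered as a dg~module
by giving the degree~\(e-i\) to an element of homological degree~\(i\) and internal degree~\(e\).
An example is the Koszul resolution of~\(\kk\),
\begin{equation}
  E=E_{0}\oplus\dots\oplus E_{s}=S\otimes\Lambda(e_{1},\dots,e_{s}),
  \qquad
  de_{i}=t_{i},
\end{equation}
which is a dg~algebra over~\(S\).
Recall that the minimal free resolution~\(Q^{(j)}\) of~\(\mm^{j}\) is linear for all~\(j\ge0\):
Its \(i\)-th term is generated in internal degree~\((i+j)p\).
Consequently, the minimal free resolution~\(G=G_{0}\oplus\dots\oplus G_{s}\) of~\(S/\mm^{q+1}\) is generated,
as a dg~module, in degrees at most
\begin{equation}
  \label{eq:def-delta}
  \delta=(s+q)p-s.
\end{equation}

We need two algebraic lemmas. They belong to the circle of ideas around Kelly's ghost lemma~\cite{Kelly}
and the level inequalities of Avramov--Buchweitz--Iyengar--Miller~\cite{ABIM}.
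The second one is a variant of the class inequality for differential modules~\cite{ABI}.

\begin{lemma}
  \label{thm:ghost}
  Let \(C\) be a dg~\(E\)-module and \(j\ge0\).
  Any morphism~\(\mm^{j}\to C\) in~\(\mathbf D(S)\) restricts to zero on~\(\mm^{j+1}\).
\end{lemma}

\begin{proof}
  The morphism is represented by a map of dg~\(S\)-modules~\(Q^{(j)}\to C\), and this map factors through~\(E\otimes_{S}Q^{(j)}\).
  The inclusion~\(\mm^{j+1}\subset\mm^{j}\) lifts to a map of resolutions~\(Q^{(j+1)}\to Q^{(j)}\).
  By linearity its image lies in~\(\mm Q^{(j)}\). Hence the composition
  \begin{equation}
    Q^{(j+1)}\longrightarrow E\otimes_{S}Q^{(j)}\longrightarrow\kk\otimes_{S}Q^{(j)}
  \end{equation}
  is zero. The second map is a quasi-isomorphism, so the first one vanishes in~\(\mathbf D(S)\).
\end{proof}

\begin{lemma}
  \label{thm:class}
  Let \(M=M_{0}\oplus\dots\oplus M_{s-1}\) be a dg~\(S\)-module such that each~\(M_{i}\) is graded free
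  and \(dM_{i}\subset M_{0}\oplus\dots\oplus M_{i-1}\).
  Then there are no maps of dg~modules \(\gamma\colon G\to M\) and \(\epsilon\colon M\to\kk\) such that \(\epsilon\gamma(1)=1\).
\end{lemma}

\begin{proof}
  Suppose that such maps exist.
  We lift \(\epsilon\) to a map~\(\chi\colon M\to E\) with \(\chi(M_{i})\subset E_{0}\oplus\dots\oplus E_{i}\), by induction on~\(i\).
  Let \(b\) be a homogeneous basis element of~\(M_{i}\).
  Then \(\chi(db)\) is a cycle in~\(E_{0}\oplus\dots\oplus E_{i-1}\) whose image in~\(\kk\) is \(\epsilon(db)=0\).
  It therefore is the boundary of some~\(c\in E_{1}\oplus\dots\oplus E_{i}\) of the same degree as~\(b\), and we set \(\chi(b)=c+\epsilon(b)\).

  Let \(\psi_{i}\colon G_{i}\to E_{i}\) be the components of~\(\chi\gamma\) that preserve the homological degree.
  The differentials of both \(G\) and~\(E\) lower this degree by exactly~\(1\), so the~\(\psi_{i}\) form a map of complexes.
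  As \(\psi_{0}(1)=1\), it lifts the projection~\(S/\mm^{q+1}\to\kk\).
  By construction \(\psi_{s}=0\). Hence the induced map
  \begin{equation}
    \kk\cong\Ext_{S}^{s}(\kk,S)\longrightarrow\Ext_{S}^{s}(S/\mm^{q+1},S)
  \end{equation}
  is zero. However, its kernel is a quotient of~\(\Ext_{S}^{s-1}(\mm/\mm^{q+1},S)\).
  This group vanishes because \(\mm/\mm^{q+1}\) has finite length and \(S\) has depth~\(s\). We have reached a contradiction.
\end{proof}

We now place ourselves in the situation of Theorem~\ref{thm:syzygy}.
For each~\(y\in Y\) choose an \(s\)-dimensional subspace of~\(V\) and a neighbourhood of~\(f^{-1}(y)\) on which it vanishes.
Let \(g\colon X\to K\) be as in Lemma~\ref{thm:nerve}, and set \(X_{j}=g^{-1}(O_{j})\).
By Lemma~\ref{thm:stars}, the open sets~\(X_{0}\),~\dots,~\(X_{q}\) cover~\(X\),
and each~\(X_{j}\) is a finite disjoint union of open sets on each of which some \(s\)-dimensional subspace~\(L\subset V\) vanishes.

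Only finitely many subspaces~\(L\) occur, and \(\kk\) is infinite. So they have a common complement~\(N\subset V\).
Let \(t_{1}\),~\dots,~\(t_{s}\) be a basis of some complement of~\(N\).
This makes \(S\) a subring of~\(R\) that maps isomorphically onto~\(R/(N)\).

Let \(\Omega(-)\) be Sullivan's commutative dg~algebra of polynomial forms with coefficients in~\(\kk\) \cite[\S 10]{FHT}.
It computes singular cohomology, which agrees with Čech cohomology for open subsets of~\(X\).
A linear choice of representatives for the classes in~\(V\) gives a map of dg~algebras~\(R\to\Omega(X)\).
Let \(E(N)\) be the Koszul complex over~\(R\) on a basis of~\(N\). For open~\(U\subset X\) we set
\begin{equation}
  A(U)=\Omega(U)\otimes_{R}E(N)
\end{equation}
and consider it as a commutative dg~algebra over~\(S\).

\begin{proposition}
  \label{thm:factorization}
  The unit map~\(S\to A(X)\) factors through~\(S/\mm^{q+1}\) in~\(\mathbf D(S)\).
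\end{proposition}

\begin{proof}
  The elements of~\(N\) are exact in every~\(A(U)\), and those of~\(L\) are exact if \(L\) vanishes on~\(U\).
  Since \(V=L\oplus N\) for each~\(L\), all~\(t_{i}\) are exact in~\(A(X_{j})\).
  Their primitives have odd degree, so choosing them defines a map of dg~\(S\)-algebras~\(E\to A(X_{j})\).

  Set \(W_{j}=X_{0}\cup\dots\cup X_{j-1}\). We show by induction that the composition
  \begin{equation}
    \label{eq:restricted-unit}
    \mm^{j}\longrightarrow S\longrightarrow A(W_{j})
  \end{equation}
  vanishes in~\(\mathbf D(S)\). This is clear for~\(j=0\) as \(W_{0}\) is empty.
  Excision for open sets holds for~\(\Omega\), hence for~\(A\) because \(E(N)\) is a finite free complex.
  The homotopy fibre of the restriction~\(A(W_{j+1})\to A(W_{j})\) is therefore isomorphic in~\(\mathbf D(S)\) to the homotopy fibre~\(C\) of
  \begin{equation}
    A(X_{j})\longrightarrow A(W_{j}\cap X_{j}).
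  \end{equation}
  By the first paragraph, \(C\) is a dg~\(E\)-module.
  If \eqref{eq:restricted-unit} vanishes, then \(\mm^{j}\to A(W_{j+1})\) factors through~\(C\).
  By Lemma~\ref{thm:ghost}, it vanishes on~\(\mm^{j+1}\).

  For~\(j=q+1\) we have \(W_{j}=X\), and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:syzygy}]
  Let \(F_{0}\leftarrow F_{1}\leftarrow\cdots\) be the minimal free resolution of~\(H^{*}(X)\) over~\(R\); it is finite.
  There is a differential on~\(F=\bigoplus_{i}F_{i}\) satisfying \(dF_{i}\subset F_{0}\oplus\dots\oplus F_{i-1}\),
  together with a quasi-isomorphism of dg~\(R\)-modules~\(F\to\Omega(X)\).
  (This is an Eilenberg--Moore resolution, see~\cite[\S 20]{FHT}.)
  Both maps in the diagram
  \begin{equation}
    A(X)\longleftarrow F\otimes_{R}E(N)\longrightarrow F\otimes_{R}R/(N)\eqqcolon\bar F
  \end{equation}
  are quasi-isomorphisms of dg~\(S\)-modules.
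  The decomposition of~\(F\) induces one of~\(\bar F\) into free \(S\)-modules~\(\bar F_{i}\), with the same property.

  Restrict to a point of~\(X\) and send the exterior generators of~\(E(N)\) to zero.
  This gives a map of dg~\(S\)-algebras~\(A(X)\to\kk\).
  Together with Proposition~\ref{thm:factorization} we obtain morphisms \(G\to\bar F\to\kk\) in~\(\mathbf D(S)\)
  whose composition sends the class of~\(1\) to~\(1\).
  Since \(G\) and~\(\bar F\) are semifree, they are represented by maps of dg~modules
  \begin{equation}
    \gamma\colon G\to\bar F
    \qquad\text{and}\qquad
    \epsilon\colon\bar F\to\kk
    \qquad\text{with}\qquad
    \epsilon\gamma(1)=1.
  \end{equation}

  Assume that \(\Tor_{s}^{R}(H^{*}(X),\kk)\) vanishes in internal degrees up to~\((s+q)p\).
  In a minimal resolution, the least degree of a generator grows by at least~\(p\) in each step.
  So for~\(i\ge s\) the generators of~\(F_{i}\) have internal degree greater than~\((i+q)p\).
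  As elements of~\(\bar F\) they have degree greater than~\((i+q)p-i\ge\delta\).
  By~\eqref{eq:def-delta}, the image of~\(\gamma\) then lies in the dg~submodule~\(\bar F_{0}\oplus\dots\oplus\bar F_{s-1}\).
  This contradicts Lemma~\ref{thm:class}.
\end{proof}

\section{Complete intersections and Koszul algebras}
\label{sec:applications}

We keep the assumption that \(\kk\) has characteristic~\(0\).

\begin{proof}[Proof of Corollary~\ref{thm:ci-koszul}]
  Let \(V=H^{p}(X)\) and \(w=\wdt_{p}(X/Y)\), and set \(r=n-w\).
  Write \(T_{i,j}\) for the part of~\(\Tor^{R}_{i}(H^{*}(X),\kk)\) of internal degree~\(jp\).
  Theorem~\ref{thm:syzygy}, applied to a map realizing the width, shows that
  \begin{equation}
    \label{eq:nonvanishing}
    T_{r,j}\ne0\quad\text{for some \(j\le r+q\).}
  \end{equation}

  A complete intersection is resolved by the Koszul complex on its relations.
  In this case \eqref{eq:nonvanishing} forces \((m_{1}+1)+\dots+(m_{r}+1)\le r+q\).
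  Hence \(r\le s\), which is part~\eqref{thm:ci}.

  In part~\eqref{thm:koszul}, the ring~\(H^{*}(X)\) is an Artinian Gorenstein quotient of~\(R\).
  Its minimal resolution is self-dual, so \(T_{r,j}\) is dual to~\(T_{w,\,n+d-j}\).
  For a Koszul algebra one has \(T_{i,l}=0\) whenever \(l>2i\).
  This is due to Backelin and Kempf, see~\cite{Kempf},~\cite{AvramovConcaIyengar}.
  Hence
  \begin{equation}
    2w\ge n+d-j\ge n+d-r-q=w+d-q.
    \qedhere
  \end{equation}
\end{proof}

\begin{remark}
  Part~\eqref{thm:ci} gives the bound~\(n-q\) for any finite complex with the rational cohomology ring of~\((S^{p})^{n}\), \(p\)~even.
  It also applies to the flag manifold of a compact semisimple Lie group,
  where the~\(m_{i}\) are the exponents of the Weyl group.
  For complete flags in~\(\C^{n+1}\) we have \(m_{i}=i\), so the width in degree~\(2\) is at least~\(n-\sqrt{2q}\).

  Part~\eqref{thm:koszul} applies to a smooth complete toric variety of complex dimension~\(d\) whose fan is a flag complex.
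  Indeed, its cohomology is the quotient of a quadratic monomial ring by a regular sequence of linear forms, hence Koszul.
  By a theorem of Dotsenko~\cite{Dotsenko}, the cohomology of the moduli space~\(\overline{\mathcal M}_{0,d+3}\) is Koszul, too.
  In both cases the width in degree~\(2\) is at least~\(d-q\).
\end{remark}

The next result includes all generalized Bott manifolds.
For earlier uses of toric varieties in covering problems, by means of cup length, see Karasev~\cite{Karasev}.

\begin{proposition}
  \label{thm:quasitoric}
  Let \(X\) be a quasitoric manifold over~\(P=\Delta^{m_{1}}\times\dots\times\Delta^{m_{n}}\), where \(1\le m_{1}\le\dots\le m_{n}\).
  With \(Y\) and~\(s\) as in Theorem~\ref{thm:main}\,\eqref{thm:main-2},
  \begin{equation*}
    \wdt_{2}(X/Y)=n-s.
  \end{equation*}
\end{proposition}

\begin{proof}
  We use the description of~\(H^{*}(X)\) by Davis--Januszkiewicz~\cite{DavisJanuszkiewicz}.
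  Each facet of~\(P\) gives a class in~\(H^{2}(X)\) that vanishes outside the preimage of this facet.
  These classes generate~\(H^{*}(X)\), subject to linear relations and to the Stanley--Reisner relations.
  The classes of the facets missing a given vertex form a basis of~\(H^{2}(X)\).

  In our case the facets fall into \(n\)~groups, one for each simplex,
  and any choice of one facet from each group gives such a basis.
  There are \(n\)~Stanley--Reisner relations, namely the products over the groups.
  So \(H^{*}(X)\) is a complete intersection with relations of degrees~\(2(m_{i}+1)\),
  and Corollary~\ref{thm:ci-koszul}\,\eqref{thm:ci} gives the lower bound.

  For the upper bound, consider the composition \(X\to P\to\Delta^{m_{1}}\times\dots\times\Delta^{m_{s}}\subset Y\).
  No point of a simplex lies on all of its facets.
  Hence each fibre misses the preimage of one facet from each of the first \(s\)~groups,
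  and the corresponding \(s\)~independent classes vanish on it.
\end{proof}

\section{Comments}
\label{sec:comments}

\subsection{Regular fibres}

For a smooth map, the fibre provided by Theorem~\ref{thm:main} cannot always be chosen to be regular.
Consider the scalar product~\(S^{2}\times S^{2}\to\R\).
Its non-empty regular fibres are diffeomorphic to~\(SO(3)\) and have no rational cohomology in degree~\(2\).
Over~\(\Q\), the bound~\(n-q=1\) is attained only by the diagonal and the antidiagonal.

\subsection{The converse of the syzygy bound}

Theorem~\ref{thm:syzygy} resembles the non-vanishing theorem of Green and Lazarsfeld \cite[Appendix]{Green}.
There, a map of low degree from a canonical curve to the projective line has fibres lying on many hyperplanes,
and this produces a long linear strand in the resolution of the canonical ring.

The converse of Theorem~\ref{thm:syzygy} fails.
Let \(X\) be the manifold of complete flags in~\(\C^{3}\), and take rational coefficients.
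Corollary~\ref{thm:ci-koszul} gives \(\wdt_{2}(X/\R)\ge1\), but the true value is~\(2\).
This follows from the separation argument that Gromov uses for real-valued maps~\cite{Gromov:2}.
Given \(f\colon X\to\R\), let \(I_{-}(t)\) and~\(I_{+}(t)\) be the subspaces of~\(H^{2}(X)\) vanishing on~\(\{f\ge t\}\) and on~\(\{f\le t\}\), respectively.
Their product is zero, and by the Mayer--Vietoris sequence their sum is the kernel of the restriction to~\(f^{-1}(t)\).
The conditions \(I_{-}(t)\ne0\) and \(I_{+}(t)\ne0\) define non-empty open subsets of~\(\R\).
If all kernels were non-zero, these subsets would cover~\(\R\) and therefore meet.
We would get two non-zero classes of degree~\(2\) with zero product.
But the only quadratic relation in~\(H^{*}(X)\) is \(x^{2}+xy+y^{2}\), which is irreducible over~\(\Q\).

\subsection{Higher degrees}

All exact values found in this paper concern the lowest positive degree.
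The map from Lemma~\ref{thm:upper} shows that the width of~\((S^{p})^{n}\) over~\(\R^{q}\) in degree~\(kp\) is at most~\(\binom{n-q}{k}\).
Our arguments do not give the matching lower bound for~\(k\ge2\).
The proof of Lemma~\ref{thm:elimination} relies on the fact that a generator used to lower the dimension vanishes on the fibres afterwards,
and this is no longer true if only a product of several generators vanishes.

\begin{question}
  Let \(p\) be even and \(k\ge2\).
  Is the rational width of~\((S^{p})^{n}\) over~\(\R^{q}\) in degree~\(kp\) equal to~\(\binom{n-q}{k}\) for all large~\(n\)?
\end{question}

\end{document}
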